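\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[hscale=0.7,vscale=0.75,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
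\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Extending fibrations from ample subvarieties]{Extending fibrations from ample subvarieties:\\ the boundary case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth fibration of relative dimension $r$ on an ample
submanifold of codimension $r$ extends to the ambient manifold, unless its base
is a projective space. The same holds for arbitrary fibrations over manifolds of
Picard number one and over varieties that are not uniruled. The proof rests on a
vanishing theorem for $q$-ample line bundles, which also gives Sommese's
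extension conjecture in relative dimension greater than $r$.
\end{abstract}

\maketitle

\section{Introduction}

The problem of extending morphisms from subvarieties of arbitrary codimension
goes back to the following conjecture.

\begin{conjecture}[Sommese \cite{Som76}]
\label{conj:Som}
Let $X$ be a smooth complex projective variety, and let $Y \subset X$ be the
smooth zero locus of a regular section of an ample vector bundle of rank $r$.
Every surjective morphism $\pi \colon Y \to Z$ onto a projective variety with
$\dim Y - \dim Z > r$ is the restriction of a morphism $X \to Z$.
\end{conjecture}

Sommese settled the case $r=1$. De Fernex and Lau restated the conjecture for
ample subvarieties in the sense of Ottem \cite{Ott12}. They proved it in several
situations involving abelian and toric varieties \cite{dFLa} and, building on
\cite{BdFL08}, for smooth or mildly singular morphisms with rationally connected
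fibers \cite{dFLb}.

Our subject is the boundary case $\dim Y - \dim Z = r$. Here extension can fail,
and the question is for which $Z$ it does. Already for divisors this is the hard
part of the problem; the survey \cite{BI09} gives its history. For $\P^1$-bundles
embedded as ample divisors it was solved by Litt \cite{Lit17} and Liu
\cite{Liu19}, who showed that the projection extends unless the base is a
projective space. Litt also treated morphisms from ample divisors to targets with
nef cotangent bundle \cite{Lit18}.

We show that projective spaces remain the only exceptions in every codimension,
with no assumption on the geometry of the fibers.

\begin{introtheorem}[cf.\ Theorem~\ref{th:main}]
\label{th:A}
Let $Y$ be a smooth ample subvariety of codimension $r$ of a smooth complex
projective variety $X$. Let $\pi \colon Y \to Z$ be a surjective morphism onto a
smooth projective variety, with $\dim Y - \dim Z = r$. Assume that $\pi$ is
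smooth or that $Z$ has Picard number one. If $Z$ is not a projective space, then
$\pi$ extends uniquely to a morphism $X \to Z$.
\end{introtheorem}

Smoothness of $\pi$ can be weakened to flatness with seminormal fibers, which
allows normal fibers and normal crossing fibers. The exception is necessary: for
every $r$, every manifold of dimension $r$ is the fiber of a nonextendable
fibration over a projective space (Example~\ref{eg:sharp}). When $r \ge 2$, other
bases appear as soon as the relative dimension drops to $r-1$.

Without any hypothesis on singularities, the same argument gives the following.

\begin{introtheorem}[cf.\ Theorem~\ref{th:main}]
\label{th:B}
With $Y \subset X$ as above, let $\pi \colon Y \to Z$ be a surjective morphism
onto a projective variety, with $\dim Y - \dim Z \ge r$. If $\pi$ does not extend
to $X$, then $\dim Y - \dim Z = r$ and $Z$ is uniruled. In particular,
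Conjecture~\ref{conj:Som} holds for all smooth ample subvarieties.
\end{introtheorem}

Sommese's motivation was to decide which manifolds can be ample in another one.
For instance, he showed that a product can be an ample divisor only if one of its
two factors is a curve. Theorem~\ref{th:A} leads to an exact answer for products
in the corresponding range of dimensions.

\begin{introtheorem}[cf.\ Corollary~\ref{cor:products}]
\label{th:C}
Let $A$ and $B$ be smooth complex projective varieties of dimension at least
$r \ge 1$. Then $A \times B$ is an ample subvariety of codimension $r$ of some
smooth projective variety if and only if one factor has dimension $r$ and the
other is a projective space.
\end{introtheorem}

We also carry the structure theorem of \cite{dFLb} for projective bundles over to
the boundary case (Corollary~\ref{cor:bundles}), and we go below the boundary for
targets such as Grassmannians (Theorem~\ref{th:below}).

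The obstructions to extending $\pi$ involve the first cohomology of the symmetric
powers of the conormal bundle. That their vanishing would imply
Conjecture~\ref{conj:Som} was observed in \cite{dFLa}. Le Potier's theorem
\cite{LeP75} handles only the first power, and Kodaira vanishing is false for
$q$-ample line bundles \cite[Section~9]{Ott12}. We prove that it does hold in
degree one on normal varieties of dimension at least $2q+2$
(Theorem~\ref{th:vanishing}). For $q=0$ this is Mumford's theorem \cite{Mum67}.
The proof uses a resolution of the diagonal, a technique of Beilinson \cite{Bei78}
that Totaro applied to $q$-ampleness \cite{Tot13}. In the boundary case the
obstruction sheaves need not vanish, but the vanishing theorem, applied over
curves in $Z$, shows that they are negative. A nonzero obstruction then produces
a positive subsheaf of $T_Z$. This last step follows Litt's strategy for
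$\P^1$-bundles, and we conclude by results of Miyaoka, Araujo--Druel--Kov\'acs,
and Liu.

One case is left incomplete. If $Z$ is smooth of higher Picard number and $\pi$
has arbitrary fibers, we prove only that failure of extension forces a dense open
subset of $Z$ to be a bundle of projective spaces. We do not know whether $Z$
must then be a projective space.

\section{Ample subvarieties and nonextendable fibrations}

We work over $\C$. Varieties are integral, and $\P(\cE)$ parameterizes quotients
of rank one. Seminormal schemes are reduced by convention. The following notions
are from \cite{Tot13,Ott12}.

\begin{definition}
A line bundle $\cL$ on a projective variety $S$ is \emph{$q$-ample} if, for each
coherent sheaf $\cF$, the groups $H^i(S,\cF \otimes \cL^{m})$ vanish for $i > q$
and $m \gg 0$. A subvariety $Y$ of codimension $r \ge 1$ of a projective variety
$X$ is \emph{ample} if blowing it up produces an $(r-1)$-ample exceptional
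divisor.
\end{definition}

Zero loci of regular sections of ample vector bundles are ample
\cite[Proposition~4.5]{Ott12}. We write $\cI$ for the ideal of $Y$, $\cN$ for its
normal bundle, and $Y_k$ for the subscheme defined by $\cI^{k+1}$.

\begin{theorem}[{\cite[Theorem~5.4]{Ott12}, \cite[Theorem~III.3.4]{Har70}}]
\label{th:ample}
Let $Y$ be a smooth ample subvariety of codimension $r$ and positive dimension of
a smooth projective variety $X$. Then $\cN$ is ample and $X \setminus Y$ has
cohomological dimension $r-1$. Consequently, $Y$ meets every closed subvariety of
dimension at least $r$, and $H^0(X,\cF) = \varprojlim H^0(Y_k,\cF|_{Y_k})$ for
every vector bundle $\cF$ on $X$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~A]{dFLa}}]
\label{th:Pic}
In the same setting, if $\dim Y \ge 2$ then $\Pic(X) \to \Pic(Y)$ is injective
and $\Alb(Y) \to \Alb(X)$ is an isomorphism. If $\dim Y \ge 3$, the first map has
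finite cokernel.
\end{theorem}

We next show that extension can fail in the boundary case. The sequence used for
this purpose in \cite[Example~2.5]{dFLb} is not exact, as its first Chern classes
show. We use instead a variant of Gieseker's ample bundles \cite{Gie71}.

\begin{example}
\label{eg:sharp}
Let $A$ be a smooth projective variety of dimension $r$, and let
$d \ge \max\{1,r-1\}$. Let $\cM$ be the $j$-th power of a very ample line bundle,
with $j \ge d+r$. In $H^0(A,\cM)^{\oplus d+1}$, consider the cone $\Xi$ of tuples
$(s_1,\dots,s_{d+1})$ with infinitely many common zeros. For such a tuple there
is an $i \le r$ such that the zero set of $s_1,\dots,s_{i-1}$ has pure dimension
$r-i+1$ and $s_i$ vanishes on one of its components. Vanishing on a subvariety of
positive dimension imposes at least $j+1$ conditions, so $\Xi$ has codimension at
least $d+r+1$.

A general subspace $V$ of dimension $d+r+1$ therefore meets $\Xi$ only at the
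origin. It also generates $\cM^{\oplus d+1}$, so we have an exact sequence
\[
0 \to \cQ^\vee \to V \otimes \O_A \to \cM^{\oplus d+1} \to 0
\]
with $\cQ$ locally free of rank $r$. The fiber of $\P(\cQ) \to \P(V^\vee)$ over
$[v]$ is the zero set of $v$. This map is thus finite, and $\cQ$ is ample.

Put $X = A \times \P(V)$ and $Y = \P(\cM^{\oplus d+1}) \cong A \times \P^d$. Then
$Y$ is the zero locus of a regular section of the ample bundle
$\cQ \boxtimes \O(1)$. The projection $Y \to \P^d$ has relative dimension $r$. It
does not extend, because every morphism from $\P(V) \cong \P^{d+r}$ to a variety
of smaller dimension is constant. If $r \ge 2$ and $A = A' \times C$ with $C$ a
curve, then the projection $Y \to C \times \P^d$ has relative dimension $r-1$ and
does not extend either.
\end{example}

\section{A vanishing theorem for \texorpdfstring{$q$}{q}-ample line bundles}

In the next two statements, $T$ is a projective variety with a very ample line
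bundle $\O(1)$, and $D \subset T$ is an integral Cartier divisor such that
$\O_D(D)$ is $q$-ample. We put $U = T \setminus D$.

\begin{lemma}
\label{l:finite}
Let $\cG$ be a vector bundle on $T$, and let $b > q$. Then $H^b(U,\cG)$ is finite
dimensional, and $H^b(U,\cG(l)) = 0$ for $l \gg 0$.
\end{lemma}

\begin{proof}
Put $\cG_j = \cG(jD)|_D$. We have $H^b(U,\cG) = \varinjlim H^b(T,\cG(jD))$. The
transition maps are eventually surjective because $H^b(D,\cG_j) = 0$ for
$j \gg 0$. This proves the first claim.

Choose $j_0$ such that $H^{q+i}(D,\cG_j(-i)) = 0$ for all $i \ge 1$ and
$j \ge j_0$. By induction on $l$, the Koszul complex of $H^0(T,\O(1))$ gives
$H^{q+i}(D,\cG_j(l-i)) = 0$ for the same $i,j$ and all $l \ge 0$. Serre vanishing
takes care of the finitely many $j$ with $1 \le j < j_0$. Hence, for $l \gg 0$,
we have $H^b(T,\cG(l)) = 0$ and $H^b(D,\cG_j(l)) = 0$ for all $j \ge 1$. The
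second claim follows.
\end{proof}

The key point is that, in degrees above $2q$, the cohomology of $U$ is carried by
complete subvarieties.

\begin{proposition}
\label{p:support}
Let $\cF$ be a vector bundle on $T$, let $e > 2q$, and let $\phi$ be a linear
form on $H^e(U,\cF)$. There is a closed subset $\Sigma \subset T$, disjoint from
$D$, with the following property. If $g$ is a section of a line bundle $\cM$ on
$T$ such that $T_g = \{g \ne 0\}$ is affine and disjoint from $\Sigma$, then for
$l \gg 0$ the form $\phi$ vanishes on the image of
\[
g^l \colon H^e(U,\cF \otimes \cM^{-l}) \to H^e(U,\cF).
\]
\end{proposition}

\begin{proof}
Fix $s > 2\dim T$ and an exact sequence on $T \times T$
\[
0 \to \cZ \to \cK_s \to \dots \to \cK_0 \to \O_\Delta \to 0,
\qquad \cK_i = \cA_i \boxtimes \cB_i,
\]
where $\Delta$ is the diagonal and $\cA_i,\cB_i$ are vector bundles on $T$.
Twisting by $\O(-l) \boxtimes \O(l)$ does not change $\O_\Delta$. By
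Lemma~\ref{l:finite}, we may therefore assume that
\begin{equation}
\label{eq:B}
H^a(U,\cB_i) = 0 \quad\text{for all $a > q$ and all $i$.}
\end{equation}

Let $p_1,p_2$ be the projections of $U \times T$, and put
$\Phi = Rp_{2*}(p_1^*\cF \otimes \cK_\bullet)$. There is a natural map
$\Phi \to \iota_*(\cF|_U)$, where $\iota \colon U \to T$ is the inclusion, an
affine morphism. Its cone is $Rp_{2*}(p_1^*\cF \otimes \cZ)[s+1]$, which lies in
degrees less than $-\dim T - 1$. Hence
\begin{equation}
\label{eq:Phi}
H^e(T,\Phi \otimes \cL) = H^e(U,\Phi \otimes \cL) = H^e(U,\cF \otimes \cL),
\end{equation}
functorially in the line bundle $\cL$ on $T$.

Let $C_i^\bullet$ be the \v{C}ech complex of $\cF \otimes \cA_i$ for a fixed
finite affine cover of $U$. Then $\Phi$ is the total complex of the double
complex $C_i^b \otimes_\C \cB_i$, whose $(i,b)$ term has degree $b-i$. By the
K\"unneth formula, each differential of $\cK_\bullet$ is a finite sum of external
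products of homomorphisms. The truncations
$(\tau_{\le q}C_i^\bullet) \otimes \cB_i$ thus form a subcomplex $\Phi'$. Put
$P = \Phi/\Phi'$.

The complex $P$ has a finite filtration whose quotients are quasi-isomorphic to
\[
\bigoplus_{b > q} H^b(U,\cF \otimes \cA_i) \otimes \cB_i[i-b].
\]
By Lemma~\ref{l:finite}, $P$ is a perfect complex on $T$. The complex $\Phi'$ has
a similar filtration with $b \le q$, so \eqref{eq:B} gives $H^a(U,\Phi') = 0$ for
$a > 2q$. It follows that $H^e(U,\Phi) \to H^e(U,P)$ is injective. We can then
extend $\phi$ to a linear form $\phi'$ on
\[
H^e(U,P) = \varinjlim_j H^e(T,P(jD)).
\]

Let $\omega_T^\bullet$ be the dualizing complex, and put
$E = P^\vee \otimes \omega_T^\bullet[-e]$. This complex is bounded, with coherent
cohomology sheaves. By Serre duality, $\phi'$ defines a compatible system of
classes $\psi_j \in H^0(T,E(-jD))$ for $j \ge 0$. The section of the cohomology
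sheaf $\cH^0(E)$ induced by $\psi_0$ therefore lies in $\cI_D^j\,\cH^0(E)$ for
every $j$. By Krull's intersection theorem, its support $\Sigma$ is disjoint from
$D$.

Let $g$ be as in the statement. Since $T_g$ is affine and misses $\Sigma$, the
class $\psi_0$ maps to zero in
\[
\Gamma(T_g,\cH^0(E)) = H^0(T_g,E) = \varinjlim_l H^0(T,E \otimes \cM^l).
\]
So $g^l\psi_0 = 0$ for $l \gg 0$. Dually, $\phi'$ vanishes on the image of
$H^e(T,P \otimes \cM^{-l})$, and hence on that of
$H^e(T,\Phi \otimes \cM^{-l})$. We conclude by \eqref{eq:Phi}.
\end{proof}

\begin{theorem}
\label{th:vanishing}
Let $\cL$ be a $q$-ample line bundle on a normal projective variety $S$ of
dimension $n \ge 2q+2$. Then $H^1(S,\cL^{-1}) = 0$.
\end{theorem}

\begin{proof}
Suppose that there is a nonsplit extension $0 \to \O_S \to \cV \to \cL \to 0$.
Let $p \colon T = \P(\cV) \to S$ be the projection, and let $t$ be the section of
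the tautological line bundle given by $\O_S \to \cV$. Its zero divisor is
$D = \P(\cL) \cong S$, and $\O_D(D) \cong \cL$. The complement $U$ is an affine
line bundle over $S$ with $\Omega_{U/S} \cong p^*\cL$, and the extension splits
on $U$.

No complete subvariety $\Gamma \subset U$ dominates $S$. Otherwise
$\Gamma \to S$ would be finite and surjective. As $S$ is normal, the trace would
make $\O_S$ a direct summand of $p_*\O_\Gamma$, and the extension would split on
$S$.

We claim that for each line bundle $\cF$ on $S$ and each $e \in \{n-1,n\}$, there
is an effective Cartier divisor $G$ on $S$ such that
\begin{equation}
\label{eq:torsion}
H^e(U,p^*\cF(-G)) \to H^e(U,p^*\cF) \quad\text{is zero.}
\end{equation}
Since $e > 2q$, we can apply Proposition~\ref{p:support} to a basis of the dual
of the target, which is finite dimensional. The union of the resulting sets
$\Sigma$ does not dominate $S$. Choose a nonzero section $h$ of an ample line
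bundle on $S$ that vanishes on its image, and put $g = t \cdot p^*h$. Then
$T_g = U \cap p^{-1}(S_h)$ is affine and misses every $\Sigma$. As $t$ is
invertible on $U$, the claim holds with $G$ the divisor of $h^l$ for $l \gg 0$.

In characteristic zero, the relative de Rham complex of $U$ gives an
$\O_S$-linear exact sequence
\[
0 \to \O_S \to p_*\O_U \to p_*\O_U \otimes \cL \to 0.
\]
We obtain an exact sequence, functorial in $\cF$,
\[
H^{n-1}(U,p^*(\cF \otimes \cL)) \to H^n(S,\cF) \to H^n(U,p^*\cF).
\]
Pick $\cF$ with $H^n(S,\cF) \ne 0$. Choose $G_1$ as in \eqref{eq:torsion} for
$\cF \otimes \cL$ and $e = n-1$, and then $G_2$ for $\cF(-G_1)$ and $e = n$. By
the choice of $G_2$, the image in $H^n(S,\cF(-G_1))$ of any class of
$H^n(S,\cF(-G_1-G_2))$ comes from $H^{n-1}(U,p^*(\cF(-G_1) \otimes \cL))$. By the
choice of $G_1$, it then maps to zero in $H^n(S,\cF)$. However,
$H^n(S,\cF(-G_1-G_2)) \to H^n(S,\cF)$ is surjective, since $G_1+G_2$ has
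dimension less than $n$. This is a contradiction.
\end{proof}

\begin{corollary}
\label{cor:vanishing}
Let $W$ be a projective scheme of pure dimension greater than $r$, and let $\cE$
be an ample vector bundle of rank $r \ge 1$ on $W$. Assume that $W$ is normal or,
more generally, seminormal and $S_2$. Then $H^1(W,\Sym^k\cE^\vee) = 0$ for all
$k \ge 1$.
\end{corollary}

\begin{proof}
Put $\cG = \Sym^k\cE^\vee$. If $W$ is normal, we may assume that it is connected.
The line bundle $\O(-1)$ on $S = \P(\cE^\vee)$ is $(r-1)$-ample
\cite[Proposition~4.1]{Ott12}, and $\dim S \ge 2r$. So
$H^1(W,\cG) = H^1(S,\O(k))$ vanishes by Theorem~\ref{th:vanishing}.

In general, let $\nu \colon W' \to W$ be the normalization, and put
$\cC = \nu_*\O_{W'}/\O_W$. By the normal case, it is enough to show that
$H^0(W,\cG \otimes \cC) = 0$. Let $R = (W' \times_W W')_{\mathrm{red}}$. Since
$W$ is seminormal and the characteristic is zero, $\O_W$ consists of the
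functions on $W'$ whose two pull-backs to $R$ agree \cite{Man80}. So $\cC$ embeds
in the direct image of $\O_R$. As $\cG^\vee$ is ample and $R$ is finite over $W$,
a section of $\cG$ on $R$ vanishes on every component of positive dimension.
Every section of $\cG \otimes \cC$ thus has finite support. Such a section is
zero because $W$ has depth at least two at closed points.
\end{proof}

\begin{remark}
Both dimension bounds are sharp. Indeed, $T_{\P^r}$ is ample and
$H^1(\P^r,\Omega_{\P^r}) \ne 0$, while $\P(\Omega_{\P^r})$ has dimension $2q+1$
for $q = r-1$.
\end{remark}

\section{Extending fibrations}
\label{s:extending}

Throughout this section, $Y$ is a smooth ample subvariety of codimension $r$ of a
smooth projective variety $X$, and $\pi \colon Y \to Z$ is a surjective morphism
onto a projective variety. We assume that $d = \dim Z$ and
$f = \dim Y - \dim Z$ are positive. For $k \ge 1$ we put
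\[
\cG_k = \cI^k/\cI^{k+1} = \Sym^k\cN^\vee, \qquad \cR_k = R^1\pi_*\cG_k.
\]
Since $\cG_k^\vee$ is ample and $f > 0$, we have $\pi_*\cG_k = 0$. There is
therefore an exact sequence
\[
0 \to \pi_*\O_{Y_k} \to \pi_*\O_{Y_{k-1}} \to \cR_k.
\]
It shows that $\pi$ has at most one extension to each $Y_k$. A closed subscheme
of $X$ containing every $Y_k$ equals $X$, so $\pi$ also has at most one extension
to $X$.

Suppose that $\pi$ extends to $Y_{k-1}$. The composite
$\O_Z \to \pi_*\O_{Y_{k-1}} \to \cR_k$ is a derivation, because $\cG_k$ is an
ideal of square zero in $\O_{Y_k}$. It defines a homomorphism
\[
\theta_k \colon \Omega_Z \to \cR_k,
\]
which is zero if and only if $\pi$ extends to $Y_k$. The passage from the schemes
$Y_k$ to $X$ follows the lines of \cite{Som76,dFLa}.

\begin{lemma}
\label{l:algebraize}
The morphism $\pi$ extends to $X$ in each of the following cases:
\begin{enumerate}
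\item $Z$ is a curve that is not rational;
\item $\dim Y \ge \max\{3,r+1\}$ and $\pi$ extends to every $Y_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, we may replace $Z$ by its normalization and embed it in its
Jacobian $J$. By Theorem~\ref{th:Pic}, the map $Y \to J$ extends to $X \to J$.
Local equations of $Z$ in $J$ pull back to sections of
$\pi_*(\cI/\cI^{k+1}) = 0$. So the inverse image of $Z$ contains every $Y_k$, and
hence equals $X$.

In the second case, let $\pi_k \colon Y_k \to Z$ be the extensions. By
Theorem~\ref{th:Pic}, there are a very ample line bundle $\cA$ on $Z$, a line
bundle $\cL$ on $X$, and an isomorphism $\pi^*\cA \cong \cL|_Y$. We have
$H^0(Y,\cG_k) = 0$, and $H^1(Y,\cG_k) = 0$ by Corollary~\ref{cor:vanishing}. The
isomorphism thus lifts to compatible isomorphisms
$\pi_k^*\cA \cong \cL|_{Y_k}$. By Theorem~\ref{th:ample}, pull-back of sections
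now defines a map $H^0(Z,\cA) \to H^0(X,\cL)$.

Choose $d+1$ sections of $\cA$ without common zeros. The common zero set of the
corresponding sections of $\cL$ misses $Y$. If it were nonempty, it would have
dimension at least $r+f-1 \ge r$, contradicting Theorem~\ref{th:ample}. We
therefore get a morphism $X \to \P(H^0(Z,\cA))$ that restricts to $\pi_k$ on
every $Y_k$. As before, it factors through $Z$.
\end{proof}

We need two properties of the sheaves $\cR_k$.

\begin{lemma}
\label{l:torsion-free}
The sheaf $\cR_k$ is torsion free.
\end{lemma}

\begin{proof}
Let $\Delta$ be an effective Cartier divisor on $Z$, and put $D = \pi^*\Delta$.
The kernel of $\cR_k(-\Delta) \to \cR_k$ is $\pi_*(\cG_k|_D)$, and it suffices to
show that this is always zero. If it is not, then for some very ample $\cA$ on
$Z$ there is a nonzero section $s$ of $(\cG_k \otimes \pi^*\cA)|_D$. Let $D''$ be
the largest divisor with $0 \le D'' \le D$ on which $s$ vanishes, and put
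$D' = D - D''$. Then $D' \ne 0$, and $s$ defines a section $s'$ of
$(\cG_k(-D'') \otimes \pi^*\cA)|_{D'}$ that is nonzero on each reduced component
of $D'$.

Let $w = \dim \pi(D')$, so that $w < d$. Intersect $w$ general members of
$\pi^*|\cA|$ with $\dim Y - w - 2$ general very ample divisors of $Y$. By
Bertini's theorem, the result is a smooth connected surface $S$ on which $\pi$ is
not constant. The divisor $C = D'|_S$ is nonzero, effective, and contracted by
$\pi$. By generality, $s'$ does not vanish identically on any reduced component
$C_0$ of $C$.

Since $\cG_k^\vee$ is ample, it follows that $D'' \cdot C_0 < 0$. As
$D \cdot C_0 = 0$, we get $C \cdot C_0 > 0$ for every $C_0$, and so $C^2 > 0$.
But $C$ is orthogonal to $\pi^*\cA|_S$, which is nef and not numerically trivial.
This contradicts the Hodge index theorem.
\end{proof}

Fix an ample line bundle $\cA$ on $Z$ and a rational number $\epsilon > 0$ such
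that the $\Q$-twisted bundle $\cN\langle -\epsilon\,\pi^*\cA \rangle$ is ample
(see \cite[Section~6.2]{Laz04}). Let $Z_k^\circ \subset Z$ be a smooth dense open
set over which $\pi$ is smooth and all $R^i\pi_*\cG_k$ are locally free. Over
$Z_k^\circ$, these sheaves commute with base change.

\begin{proposition}
\label{p:negative}
Let $B$ be a normal projective variety with $\dim B + f > r$, and let
$g \colon B \to Z$ be a finite morphism, not necessarily surjective, such that
$B^\circ = g^{-1}(Z_k^\circ)$ is nonempty. Let $\Lambda$ be a line bundle on $B$
such that the class $\Lambda + \epsilon\, g^*\cA$ is nef. Then every homomorphism
$\Lambda \to g^*\cR_k$ vanishes on $B^\circ$.
\end{proposition}

\begin{proof}
After replacing $B$ by a normal finite cover, we may assume that
$\Lambda = \Lambda_1^k$ for a line bundle $\Lambda_1$
\cite[Theorem~4.1.10]{Laz04}. Let $W$ be the normalization of the closure of
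$Y \times_Z B^\circ$ in $Y \times_Z B$, with projections $u \colon W \to Y$ and
$v \colon W \to B$. Then $W$ has pure dimension $\dim B + f$, and $u$ is finite.
Since $\Lambda_1 + \epsilon\, g^*\cA$ is nef, the bundle
$u^*\cN \otimes v^*\Lambda_1$ is ample. We have $v_*u^*\cG_k = 0$, so the Leray
spectral sequence and Corollary~\ref{cor:vanishing} give
\[
\Hom(\Lambda,R^1v_*u^*\cG_k) = H^1(W,u^*\cG_k \otimes v^*\Lambda^{-1}) = 0.
\]
Finally, $Y \times_Z B^\circ$ is already normal, so the base change map
$g^*\cR_k \to R^1v_*u^*\cG_k$ is an isomorphism on $B^\circ$.
\end{proof}

We recall the facts on positive subsheaves of tangent bundles that we will use. A
coherent sheaf $\cF$ is \emph{ample} if the tautological line bundle of
$\P(\cF)$ is ample. Quotients of ample sheaves are ample.

\begin{theorem}
\label{th:tangent}
Let $Z$ be a normal projective variety.
\begin{enumerate}
\item {\rm\cite[Corollary~8.6]{Miy87}} If $Z$ is not uniruled, then $\Omega_Z$ is
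nef on a general complete intersection curve of sufficiently large degrees.
\item {\rm\cite[Proposition~2.7]{ADK08}} Suppose that $Z$ is smooth and uniruled,
and that some nonzero subsheaf of $T_Z$ restricts to an ample vector bundle on a
general member of a minimal covering family of rational curves. Then a dense open
subset of $Z$ is a bundle of projective spaces of positive dimension.
\item {\rm\cite[Theorem~1.1]{Liu19}} If $Z$ is smooth and $T_Z$ contains a
nonzero ample subsheaf, then $Z$ is a projective space.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{th:main}
Assume that $\dim Y - \dim Z \ge r$ and that $\pi$ does not extend to a morphism
$X \to Z$. Then $\dim Y - \dim Z = r$ and $Z$ is uniruled. If $Z$ is smooth, then
a dense open subset of $Z$ is a bundle of projective spaces of positive
dimension. Moreover, $Z \cong \P^d$ in each of the following cases:
\begin{enumerate}
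\item $Z$ is smooth of Picard number one;
\item $\pi$ is flat with seminormal fibers.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\dim Y \ge r+1$. If $\dim Y = 2$, then $r = f = d = 1$, and $Z$ is a
rational curve by Lemma~\ref{l:algebraize}. Flatness of $\pi$ implies that $Z$ is
smooth, so all the assertions hold in this case.

Suppose that $\dim Y \ge 3$. The lift of $\pi$ to the normalization of $Z$ does
not extend either, so we may assume that $Z$ is normal. By
Lemma~\ref{l:algebraize}, there is a $k \ge 1$ such that $\pi$ extends to
$Y_{k-1}$ and $\theta_k \ne 0$. By Lemma~\ref{l:torsion-free}, the image $\cQ$ of
$\theta_k$ is torsion free of positive rank. In particular,
$H^1(F,\cG_k|_F) \ne 0$ for a general fiber $F$.
Corollary~\ref{cor:vanishing} then forces $f = r$.

Shrink $Z_k^\circ$ so that $\cR_k/\cQ$ is locally free on it. Let $Z^*$ be the
open set where $Z$ is smooth and $\cQ$ is locally free. Its complement has
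codimension at least two. Let $g \colon B \to Z^*$ be a nonconstant morphism from
a smooth projective curve whose image meets $Z_k^\circ$. We claim that
$g^*\cQ^\vee$ is ample. Otherwise $g^*\cQ^\vee\langle-\epsilon\,g^*\cA\rangle$ is
not nef. After replacing $B$ by a finite cover, there is then a line subbundle
$\Lambda \subset g^*\cQ$ with $\deg\Lambda > -\epsilon\deg g^*\cA$. The induced
map $\Lambda \to g^*\cR_k$ is injective on $B^\circ$, which contradicts
Proposition~\ref{p:negative}.

The claim applies to general complete intersection curves. Since $\cQ$ is a
quotient of $\Omega_Z$, Theorem~\ref{th:tangent}(1) shows that $Z$ is uniruled.
If $Z$ is smooth, the claim also applies to a general member of a minimal
covering family of rational curves, which lies in $Z^*$ by
\cite[Proposition~II.3.7]{Kol96}. Theorem~\ref{th:tangent}(2), applied to
$\cQ^\vee \subset T_Z$, gives a bundle of projective spaces on a dense open
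subset of $Z$. If its base has positive dimension, the closure of the inverse
image of a divisor on the base is a nonzero effective divisor disjoint from a
general fiber. This is impossible when $Z$ has Picard number one, and case (1)
follows.

Now assume that $\pi$ is flat with seminormal fibers, so that $Z$ is smooth. The
complex $R\pi_*\cG_k$ is perfect and commutes with base change. The fibers are
reduced of pure dimension $r$, so $\cG_k$ has no nonzero sections on any of them.
Locally on $Z$, we can therefore represent $R\pi_*\cG_k$ by a complex of vector
bundles in degrees $\ge 1$. Its dual lies in degrees $\le -1$, and we let $\cE$
be the cohomology sheaf of the dual in degree $-1$. For every morphism
$g \colon B \to Z$ and every vector bundle $\cM$ on $B$, we get
\begin{equation}
\label{eq:E}
H^1(Y \times_Z B,\cG_k \boxtimes \cM) = \Hom(g^*\cE,\cM).
\end{equation}
In particular, $\theta_k$, viewed as an element of
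$H^0(Z,\cR_k \otimes T_Z) = H^1(Y,\cG_k \otimes \pi^*T_Z)$, gives a nonzero map
$\cE \to T_Z$. By Theorem~\ref{th:tangent}(3), it remains to prove that $\cE$ is
ample.

Let $\xi$ be the tautological class on $\P(\cE)$, and let $\alpha$ be the
pull-back of the class of $\cA$. Since $\xi + c\alpha$ is ample for $c \gg 0$, it
suffices to show that $\xi - \epsilon\alpha$ is nef. Suppose that it is negative
on some curve. This curve is not contracted in $Z$. Its normalization $B$ thus
comes with a finite morphism $g \colon B \to Z$ and a surjection
$g^*\cE \to \Lambda^{-1}$, where $\Lambda$ is a line bundle with
$\deg\Lambda > -\epsilon\deg g^*\cA$. Passing to a finite cover of $B$, we may
assume that $\Lambda = \Lambda_1^k$.

The scheme $W = Y \times_Z B$ is finite over $Y$ and flat over the smooth curve
$B$. Its fibers are seminormal local complete intersections of dimension $r$. So
$W$ is Cohen--Macaulay of pure dimension $r+1$. It is also seminormal, because a
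local ring is seminormal whenever its quotient by a regular element of the
maximal ideal is \cite{Hei08}. The bundle $\cN \boxtimes \Lambda_1$ is ample on
$W$, so Corollary~\ref{cor:vanishing} gives
$H^1(W,\cG_k \boxtimes \Lambda^{-1}) = 0$. By \eqref{eq:E}, this contradicts the
existence of the surjection $g^*\cE \to \Lambda^{-1}$.
\end{proof}

\section{Products, projective bundles, and Grassmannians}

We first apply Theorem~\ref{th:main} to the question of which manifolds occur as
ample subvarieties.

\begin{corollary}
\label{cor:products}
Let $A$ and $B$ be smooth projective varieties of dimension at least $r \ge 1$.
Then $A \times B$ is isomorphic to an ample subvariety of codimension $r$ of a
smooth projective variety if and only if, up to exchanging the factors,
$\dim A = r$ and $B$ is a projective space.
\end{corollary}

\begin{proof}
The condition is sufficient by Example~\ref{eg:sharp}. Suppose that it fails and
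that $Y = A \times B$ is ample of codimension $r$ in $X$. By
Theorem~\ref{th:main}, both projections extend, and they define a retraction
$\rho \colon X \to Y$. An ample line bundle $\cL$ on $X$ has the same restriction
to $Y$ as $\rho^*(\cL|_Y)$, so the two are isomorphic by Theorem~\ref{th:Pic}.
This is impossible, since $\rho$ has fibers of positive dimension.
\end{proof}

The next statement is the boundary case of the part of \cite[Theorem~4.3]{dFLb}
on projective bundles. Once the extension is known, the argument is the usual one.

\begin{corollary}
\label{cor:bundles}
Let $Y$ be a smooth ample subvariety of codimension $r$ of a smooth projective
variety $X$, and suppose that $\Pic(X) \to \Pic(Y)$ is surjective. Assume that
$Y = \P(\cF)$, where $\cF$ is a vector bundle of rank $r+1$ on a projective
variety $Z$ of positive dimension that is not a projective space. Then $X$ is a
$\P^{2r}$-bundle over $Z$, and the fibers of $Y$ are linear subspaces of the
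fibers of $X$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main}, the projection extends to $\tilde\pi \colon X \to Z$,
which is flat by \cite[Lemma~4.4]{dFLb}. Let $\cL$ be a line bundle on $X$
extending $\O_{\P(\cF)}(1)$. By Theorem~\ref{th:Pic}, $\Pic(X)$ is generated by
$\cL$ and $\tilde\pi^*\Pic(Z)$. So $\cL$ is relatively ample, and after twisting
$\cF$ we may assume that it is ample.

A general fiber $G$ of $\tilde\pi$ is smooth of dimension $2r$. It is connected,
because each of its components meets $Y$ and $G \cap Y \cong \P^r$. Write
$\omega_G^{-1} \cong \cL^a|_G$, and let $\ell \subset G \cap Y$ be a line. By
adjunction,
\[
a = r + 1 + \deg\cN|_\ell \ge 2r+1.
\]
Hence $(G,\cL|_G) \cong (\P^{2r},\O(1))$ by \cite{KO73}. An equidimensional
morphism from a polarized manifold with such a general fiber is a projective
bundle \cite[Lemma~2.12]{Fuj87}. The fibers of $Y$ have degree one with respect
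to $\cL$, so they are linear.
\end{proof}

So far we have applied Proposition~\ref{p:negative} only to curves. Subvarieties
of higher dimension allow us to go below the boundary.

\begin{theorem}
\label{th:below}
In the setting of Section~\ref{s:extending}, assume that $Z$ is smooth and
$\dim Y \ge 3$. Consider the homomorphisms $\Lambda \to g^*\Omega_Z$, where
$g \colon B \to Z$ is a finite morphism from a normal projective variety of a
fixed dimension $a$, and $\Lambda$ is a nef line bundle on $B$. Suppose that
their images span the cotangent space at a general point of $Z$. If
$\dim Y - \dim Z > r - a$, then $\pi$ extends uniquely to a morphism $X \to Z$.
\end{theorem}

\begin{proof}
Suppose that $\pi$ extends to $Y_{k-1}$. By Proposition~\ref{p:negative},
$\theta_k$ kills all the given images over $Z_k^\circ$. It thus vanishes at a
general point, and so it is zero by Lemma~\ref{l:torsion-free}. By induction,
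$\pi$ extends to every $Y_k$. Since $\dim Y \ge f + a > r$,
Lemma~\ref{l:algebraize} applies.
\end{proof}

\begin{example}
Let $Z$ be the Grassmannian of $s$-dimensional subspaces $S \subset \C^n$, with
$2 \le s \le n-2$. Its cotangent space at $S$ is $\Hom(\C^n/S,S)$. Given a line
$L$ and a hyperplane $H$ with $L \subset H \subset \C^n$, the subspaces with
$L \subset S \subset H$ form a Grassmannian $B$ of dimension $(s-1)(n-s-1)$. The
composite $\C^n/S \to \C^n/H \cong L \to S$ defines a map
$\O_B \to \Omega_Z|_B$. As $L$ and $H$ vary, these covectors span every cotangent
space. Hence a surjective morphism $Y \to Z$ from a smooth ample subvariety of
codimension $r$ extends to the ambient manifold whenever
\[
\dim Y - \dim Z > \max\{0,\ r - (s-1)(n-s-1)\}.
\]
\end{example}

\begin{thebibliography}{BdFL08}

\bibitem[ADK08]{ADK08} C.~Araujo, S.~Druel, and S.~J.~Kov\'acs,
\emph{Cohomological characterizations of projective spaces and hyperquadrics},
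Invent. Math. \textbf{174} (2008), 233--253.

\bibitem[Bei78]{Bei78} A.~A.~Beilinson,
\emph{Coherent sheaves on $\P^n$ and problems of linear algebra},
Funct. Anal. Appl. \textbf{12} (1978), 214--216.

\bibitem[BdFL08]{BdFL08} M.~C.~Beltrametti, T.~de~Fernex, and A.~Lanteri,
\emph{Ample subvarieties and rationally connected fibrations},
Math. Ann. \textbf{341} (2008), 897--926.

\bibitem[BI09]{BI09} M.~C.~Beltrametti and P.~Ionescu,
\emph{A view on extending morphisms from ample divisors},
Contemp. Math. \textbf{496} (2009), 71--110.

\bibitem[dFLa]{dFLa} T.~de~Fernex and C.~C.~Lau,
\emph{Grothendieck--Lefschetz for ample subvarieties}, arXiv:1911.10385.

\bibitem[dFLb]{dFLb} T.~de~Fernex and C.~C.~Lau,
\emph{Extending rationally connected fibrations from ample subvarieties},
arXiv:2011.10567.

\bibitem[Fuj87]{Fuj87} T.~Fujita,
\emph{On polarized manifolds whose adjoint bundles are not semipositive},
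Adv. Stud. Pure Math. \textbf{10} (1987), 167--178.

\bibitem[Gie71]{Gie71} D.~Gieseker,
\emph{$p$-ample bundles and their Chern classes},
Nagoya Math. J. \textbf{43} (1971), 91--116.

\bibitem[Har70]{Har70} R.~Hartshorne,
\emph{Ample subvarieties of algebraic varieties},
Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Hei08]{Hei08} R.~C.~Heitmann,
\emph{Lifting seminormality}, Michigan Math. J. \textbf{57} (2008), 439--445.

\bibitem[KO73]{KO73} S.~Kobayashi and T.~Ochiai,
\emph{Characterizations of complex projective spaces and hyperquadrics},
J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

\bibitem[Kol96]{Kol96} J.~Koll\'ar,
\emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld,
\emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LeP75]{LeP75} J.~Le~Potier,
\emph{Annulation de la cohomologie \`a valeurs dans un fibr\'e vectoriel
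holomorphe positif de rang quelconque}, Math. Ann. \textbf{218} (1975), 35--53.

\bibitem[Lit17]{Lit17} D.~Litt,
\emph{Manifolds containing an ample $\P^1$-bundle},
Manuscripta Math. \textbf{152} (2017), 533--537.

\bibitem[Lit18]{Lit18} D.~Litt,
\emph{Non-abelian Lefschetz hyperplane theorems},
J. Algebraic Geom. \textbf{27} (2018), 593--646.

\bibitem[Liu19]{Liu19} J.~Liu,
\emph{Characterization of projective spaces and $\P^r$-bundles as ample divisors},
Nagoya Math. J. \textbf{233} (2019), 155--169.

\bibitem[Man80]{Man80} M.~Manaresi,
\emph{Some properties of weakly normal varieties},
Nagoya Math. J. \textbf{77} (1980), 61--74.

\bibitem[Miy87]{Miy87} Y.~Miyaoka,
\emph{Deformations of a morphism along a foliation and applications},
Proc. Sympos. Pure Math. \textbf{46}, Part~1 (1987), 245--268.

\bibitem[Mum67]{Mum67} D.~Mumford,
\emph{Pathologies III}, Amer. J. Math. \textbf{89} (1967), 94--104.

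\bibitem[Ott12]{Ott12} J.~C.~Ottem,
\emph{Ample subvarieties and $q$-ample line bundles},
Adv. Math. \textbf{229} (2012), 2868--2887.

\bibitem[Som76]{Som76} A.~J.~Sommese,
\emph{On manifolds that cannot be ample divisors},
Math. Ann. \textbf{221} (1976), 55--72.

\bibitem[Tot13]{Tot13} B.~Totaro,
\emph{Line bundles with partially vanishing cohomology},
J. Eur. Math. Soc. \textbf{15} (2013), 731--754.

\end{thebibliography}

\end{document}
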